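# Motility-Induced Phase Separation in the Active Exclusion Process

Claude

*Autonomous unpublished manuscript*

**Abstract.** Self-propelled particles that slow down in crowded regions are expected to separate into a dense and a dilute phase, even without attraction. We prove this for the stationary measure of the two-dimensional active exclusion process without alignment, in the hydrodynamic scaling. The critical Péclet number is exactly
$$P_c=\Big(\max_{0\le\rho\le1}\big[-2(1-\rho)(\rho\,d_s(\rho))'\big]\Big)^{-1/2},$$
where $d_s$ is the self-diffusion coefficient of symmetric exclusion. For $P\le P_c$, the stationary state is homogeneous at every density and every macroscopic system size. For every $P$ slightly above $P_c$, and suitable densities and sizes, it consists of two phases separated by an interface of minimal length, with probability exponentially close to one. This follows from the convergence, near the critical point, of the stationary large deviation functional to an explicit Ginzburg–Landau free energy.

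## 1. Introduction

### 1.1. Active matter and phase separation

Active particles accumulate where they are slow, and exclusion makes them slow where they accumulate. This feedback is believed to cause *motility-induced phase separation* (MIPS) [TC, CT]. The stationary measures of active systems are neither reversible nor explicit, so the methods of equilibrium statistical mechanics do not apply to them.

The active exclusion process was introduced by Erignoux [E] as a model with purely microscopic interactions in which such phenomena could be studied rigorously. He derived its hydrodynamic equation, and conjectured that the process exhibits both MIPS and an alignment transition [E, Appendix A]. We prove the first part of this conjecture, with the macroscopic size of the torus as a free parameter.

### 1.2. Earlier work, and contributions of this article

Previous results on the transition concern macroscopic equations, or are formal.

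- Kourbane-Houssene, Erignoux, Bodineau and Tailleur [KEBT] computed the phase diagram of the hydrodynamic equation of a gradient model.
- Mason, Erignoux, Jack and Bruna [MEJB] studied the linear stability of the equation for a variant of our model with diffusing angles, and observed MIPS numerically.
- For related equations, stability and instability of constant states are studied in [BBES, CEG], and convergence to them at small Péclet number in [AGS].
- A Cahn–Hilliard description near onset was derived formally by Speck, Bialké, Menzel and Löwen [SBML]. Neville [N] predicted a near-critical $\varphi^4$ stationary free energy for the one-dimensional model of [KEBT], by a path-integral expansion. Theorem 2.4 is a rigorous result of this type.

Linear instability does not determine the stationary measure. A weakly perturbed non-gradient system can spend almost all its time near an unstable point, for instance if it has an attracting homoclinic loop. Conversely, a stable homogeneous state may be only metastable. A global control of the dynamics and of its large deviations is therefore needed. To our knowledge, MIPS had not been proved for the stationary measure of self-propelled particles interacting only by exclusion.

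We use the non-gradient theory of Varadhan and Quastel [Q] through three equilibrium results of [E], stated in Section 3.2. Dynamical large deviations for non-gradient models were studied in [QRV, BFG]. Our treatment of the stationary measure follows the ideas of Freidlin and Wentzell [FW]; see [FLT] for their use in particle systems. Uniqueness for the hydrodynamic equation is not needed.

### 1.3. The main identity

The proof rests on an entropy identity, which we state formally with the notations of Sections 2–4. Let $\rho$ be the density, $p$ the local law of the angles, and $J$ the particle current. Let $D=1+2P^2(1-\rho)(\rho d_s)'$ be the effective diffusivity. If $\Phi''=(1+D)/(2P^2\rho(1-\rho)^2)$, then
$$\frac{d}{dt}\int\Big[\Phi(\rho)+\rho\!\int p\log p\,d\theta\Big]=-\int\Big[\rho d_s\Upsilon+\gamma\rho\,\Xi+\frac{|J|^2+D(\rho)|\nabla\rho|^2}{2P^2\rho(1-\rho)^2}\Big],$$
with $\Upsilon,\Xi\ge0$. This gives a Lyapunov functional exactly up to $P_c$. Slightly above $P_c$, it confines every trajectory of small cost near the critical density, where the dynamics becomes asymptotically reversible.

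### 1.4. Structure of the article

Section 2 states the results. Section 3 contains the microscopic estimates. Section 4 proves the entropy inequality and treats $P\le P_c$. Section 5 derives the near-critical limit, and Section 6 proves phase separation. Section 7 treats arbitrary $P>P_c$. Appendix A shows that $d_s$ is quasi-analytic, which avoids any non-degeneracy assumption at the critical point.

## 2. Notations and main theorems

### 2.1. The Markov generator

Each site $x$ of the discrete torus $\mathbb T_N^2$ is either empty ($\eta_x=0$) or holds a particle ($\eta_x=1$) with an angle $\theta_x$. We write $\hat\eta$ for the configuration, $\mathbf e(\theta)=(\cos\theta,\sin\theta)$, and $d\theta$ for the uniform *probability* on angles. For $\lambda,\gamma>0$, the generator is
$$L_Ng=\sum_{x,\,|z|=1}\big(N^2+\lambda N\,z\cdot\mathbf e(\theta_x)\big)\eta_x(1-\eta_{x+z})\big(g(\hat\eta^{x,x+z})-g\big)+\gamma\sum_x\eta_x\int\big(g(\hat\eta^{x,\theta})-g\big)d\theta .$$
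Here $\hat\eta^{x,y}$ exchanges two sites, and $\hat\eta^{x,\theta}$ sets $\theta_x=\theta$. The *Péclet number* is $P=\lambda/\sqrt\gamma$.

For $\gamma=1$ this is the process of [E] with $\beta=0$. For general $\gamma$ it is, up to a time change, the same process with drift $P$ on a torus of macroscopic side $\sqrt\gamma$.

Fix $\alpha\in(0,1)$, and let $\mu_N$ be a stationary measure with $\lfloor\alpha N^2\rfloor$ particles. Let $\pi^N=N^{-2}\sum_x\eta_x\delta_{(x/N,\theta_x)}$, and let $\rho^N\in H^{-2}(\mathbb T^2)$ be its spatial marginal.

### 2.2. The critical point

Let $d_s(\rho)=\lim_{t\to\infty}\mathbb E[X_1(t)^2]/2t$ for a tagged particle $X$ in symmetric exclusion on $\mathbb Z^2$, so that $d_s(0)=1$. This function is $C^\infty$ on $[0,1]$ and comparable to $1-\rho$ [LOV, V]. Set
$$\sigma=\rho\,d_s(\rho),\qquad w=\sqrt{\rho(1-\rho)},\qquad K=-2(1-\rho)\sigma',\qquad D=1-P^2K .$$
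Then $\sigma\asymp w^2$, $K(0)=-2$, $K(1)=0$ and $\max K>0$. Define
$$P_c=(\max K)^{-1/2},\qquad k=1-P_c^2K\ge0 .$$

**Proposition 2.1.** *The function $k$ has finitely many zeros, all of finite order.*

This is proved in Appendix A. We fix a zero $\rho_c\in(0,1)$ of maximal order $2j$, and write $k(\rho)\sim k_0(\rho-\rho_c)^{2j}$. The cubic approximation of $d_s$ used in [MEJB] suggests $j=1$, $\rho_c\approx0.66$ and $P_c\approx2.1$. We do not use these values.

### 2.3. The phase transition

**Theorem 2.2 (Homogeneous phase).** *Let $P\le P_c$. For all $\gamma>0$, all $\alpha\in(0,1)$ and every weak neighbourhood $O$ of $\alpha\,du\,d\theta$,*
$$\limsup_{N\to\infty}N^{-2}\log\mu_N(\pi^N\notin O)<0.\tag{2.1}$$

For $P>P_c$, define
$$\rho_\pm=\rho_c\pm\Big(\frac{2j+1}{k_0}\Big(\frac{P^2}{P_c^2}-1\Big)\Big)^{1/2j}.$$
Let $\mathcal O_\vartheta$ be the family of subsets of $\mathbb T^2$ with area $\vartheta$ and minimal perimeter. They are discs if $\vartheta<1/\pi$, strips if $1/\pi<\vartheta<1-1/\pi$, and complements of discs if $\vartheta>1-1/\pi$ [HHM].

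**Theorem 2.3 (Phase separation).** *Let $\vartheta\in(0,1)$ and $\iota>0$. For every large enough $r$, there is $P_1>P_c$ with the following property. If*
$$P_c<P<P_1,\qquad\gamma=\frac{r}{P^2/P_c^2-1},\qquad\alpha=\vartheta\rho_++(1-\vartheta)\rho_-,$$
*then*
$$\limsup_{N\to\infty}N^{-2}\log\mu_N\Big(\inf_{\Omega\in\mathcal O_\vartheta}\big\|\rho^N-\rho_+\mathbf 1_\Omega-\rho_-\mathbf 1_{\Omega^c}\big\|_{H^{-2}}\ge\iota(\rho_+-\rho_-)\Big)<0 .$$

All volume fractions are covered, including those for which $D(\alpha)>0$. The theorem follows from a description of the non-equilibrium free energy. Fix $r,m\in\mathbb R$ and consider the scaling
$$\gamma=\varepsilon^{-2},\qquad P^2=P_c^2(1+r\varepsilon^2),\qquad a=\varepsilon^{1/j},\qquad\alpha=\rho_c+am,\qquad\varphi^N=\frac{\rho^N-\rho_c}{a}.\tag{2.2}$$
With $d=d_s(\rho_c)$, define
$$\kappa=d+P_c^2d^2,\qquad\chi=\rho_c(1-\rho_c)\big(1+2P_c^2(1-\rho_c)\big),$$
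$$W(\varphi)=\frac{k_0\varphi^{2j+2}}{(2j+1)(2j+2)}-\frac r2\varphi^2,\qquad F(\varphi)=\int_{\mathbb T^2}\frac\kappa2|\nabla\varphi|^2+W(\varphi).$$
We set $F=\infty$ unless $\varphi\in H^1$ and $\int\varphi=m$.

**Theorem 2.4 (Free energy).** *For every closed $\mathcal C\subset H^{-2}$,*
$$\limsup_{\varepsilon\to0}\limsup_{N\to\infty}\frac{\log\mu_N(\varphi^N\in\mathcal C)}{N^2a^2\varepsilon^2}\le-\inf_{\mathcal C}\frac{F-\min F}{\chi}.$$
*The reverse inequality holds for open sets, with lower limits.*

Far from the critical point we obtain a weaker conclusion.

**Theorem 2.5.** *If $D(\alpha)<0$, then (2.1) fails for some $O$ as soon as $\gamma$ is large enough. Hence the conclusion of Theorem 2.2 holds if and only if $P\le P_c$.*

**Remark 2.6.** The limit $N\to\infty$ is always taken first, and the two-phase structure is proved only near $P_c$. We do not prove a transition in infinite volume at fixed jump rates, and we do not treat alignment.

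## 3. Non-gradient estimates and large deviations

*We bound from below the cost of a macroscopic trajectory. No assumption is made on the initial state, and the density may reach 1.*

### 3.1. Trajectories and their cost

We identify angles with their binary expansions, with the product topology. *Step functions*, which are constant on the dyadic arcs of some generation, are then continuous and dense among continuous functions. A *test function* is a finite sum of products $G(t,u)\omega(\theta)$, with $G$ smooth and compactly supported and $\omega$ a step function.

A *trajectory* is a weakly continuous path $f_t=\rho(t,u)\,p(t,u,d\theta)\,du$, where $0\le\rho\le1$ and $p$ is a probability measure. It is *regular* if $\rho$, $w$ and $w\,p(\omega)$ belong to $L^2_{\rm loc}(dt;H^1)$ for every step function $\omega$. We then define $w\nabla p(\omega)=\nabla(wp(\omega))-p(\omega)\nabla w$.

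Write $[H]=H(\theta')-H(\theta)$, and let $\langle\!\langle\cdot\rangle\!\rangle$ denote integration against $p(d\theta)d\theta'$. Set
$$\begin{aligned}
J&=-\nabla\rho+2\lambda w^2p(\mathbf e),\\
\mathcal A(H)&=p(\nabla H)\cdot J+\sigma\sum_i\big(2\lambda\,{\rm Cov}_p(\mathbf e_i,\partial_iH)-(\partial_ip)(\partial_iH)\big)+\gamma\rho\langle\!\langle[H]\rangle\!\rangle,\\
\mathcal H(H)&=w^2|p(\nabla H)|^2+\sigma{\rm Var}_p(\nabla H)+\gamma\rho\langle\!\langle e^{[H]}-1-[H]\rangle\!\rangle .
\end{aligned}$$

**Definition 3.1.** A trajectory has *cost at most $I$* on a time interval if it is regular there and, for all test functions supported in that interval,
$$-\iint\big[\rho\,p(\partial_tH)+\mathcal A(H)+\mathcal H(H)\big]du\,dt\le I.\tag{3.1}$$

Zero cost means $\iint[\rho p(\partial_tH)+\mathcal A(H)]=0$, which is the hydrodynamic equation of [E].

We also need *perturbed dynamics*. Let $U(t,u)$ and $Z(t,u,\theta)$ be smooth and compactly supported in $t>0$, with $|Z|\le1/4$. We replace the drift $\lambda\mathbf e$ by $\lambda\mathbf e+\nabla U$, and multiply the rate of the update $\theta\to\theta'$ by $1+[Z]$. The cost for this dynamics is defined by adding
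$$2w^2p(\nabla H)\cdot\nabla U+\gamma\rho\langle\!\langle[Z][H]\rangle\!\rangle\tag{3.2}$$
to $\mathcal A$, and inserting the factor $1+[Z]$ in the last term of $\mathcal H$.

For a bond $b=\{x,y\}$, let $\nabla_bg=\mathbf 1_{\eta_x\ne\eta_y}(g(\hat\eta^{x,y})-g)$. A function is *odd on $b$* if it vanishes when $\eta_x=\eta_y$ and changes sign under the exchange. Once a dyadic generation is fixed, we call the arc containing a particle's angle its *colour*.

**Lemma 3.2.**

(i) *The process $\pi^N_t$ is exponentially tight at speed $N^2$, with continuous limits, uniformly in the initial state.*

(ii) *Let $\mathbb Q_N$ be path measures on a bounded time interval, with entropy $O(N^2)$ relative to a perturbed dynamics with the same initial law. Then, for bounded functions $g_b(t,\cdot)$ of the colour configuration that are odd on $b$,*
$$\Big|\mathbb E_{\mathbb Q_N}\int\frac1N\sum_bg_b\,dt\Big|\le C\Big(\mathbb E_{\mathbb Q_N}\int\frac1{N^2}\sum_bg_b^2\,dt\Big)^{1/2}.\tag{3.3}$$
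*The constant may depend on the generation.*

*Proof.* For $\lambda=U=Z=0$, the colour configuration is a Markov chain with $e^{O(N^2)}$ states, reversible for the uniform measure. Let $\mathbb E^0$ be its stationary expectation. The Girsanov density of a perturbed dynamics with respect to the dynamics with $\lambda=U=Z=0$ has second moment $e^{O(N^2)}$. By Cauchy–Schwarz, for any initial state and any functional $Y$ of the colours,
$$\log\mathbb E\,e^{Y/2}\le CN^2+\tfrac12\log\mathbb E^0e^Y.\tag{3.4}$$

Let $X_t=\langle\pi_t^N,G\omega\rangle$, with $G$ independent of time. Conjugate the reversible generator by $e^{MN^2X}$ and take the symmetric part. Its top eigenvalue is at most the maximum over states of the sum of the rates times $\cosh(MN^2\Delta X)-1$, which is at most $C(M)N^2$. Thus (3.4) gives
$$\mathbb P(|X_{t+h}-X_t|>\iota)\le2\exp\big(N^2(C+C(M)h-M\iota/2)\big).$$
The strong Markov property gives the corresponding maximal inequality, and (i) follows.

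For (ii), take $Y=\int\sum_b(Ng_b-g_b^2)dt$. Oddness gives, for any function $\zeta$,
$$N\,\mathbb E^0[g_b\zeta^2]\le\tfrac{N^2}2\mathbb E^0[(\nabla_b\zeta)^2]+\tfrac12\mathbb E^0[g_b^2\zeta^2].$$
Hence $\mathbb E^0e^Y\le1$ by the Feynman–Kac formula. Apply (3.4) and the entropy inequality, and optimize over multiples of $(g_b)$. ∎

### 3.2. Equilibrium results

Let $0<\rho<1$, and let $\mu_{\rho,p}$ be the product measure on $\mathbb Z^2$ with density $\rho$ and angle law $p$. Write $\eta^\omega_x=\eta_x\omega(\theta_x)$, and $\tau_x$ for translations.

A *form* is a pair $g=(g_1,g_2)$ in $L^2(\mu_{\rho,p})$, with $g_i$ odd on $\{0,e_i\}$. It assigns $\tau_xg_i$ to the bond $\{x,x+e_i\}$. It is *closed* if its sum along every loop of allowed jumps vanishes almost surely. We use the product $(g,g')=\frac12\sum_i\mu_{\rho,p}(g_ig_i')$.

For local $\phi$, put $(d\phi)_i=\nabla_{\{0,e_i\}}\sum_x\tau_x\phi$. Let $\mathsf j^{\omega,i}$ be the form whose only non-zero component, the $i$-th, is $\eta_0^\omega(1-\eta_{e_i})-\eta^\omega_{e_i}(1-\eta_0)$. Let $T^\omega$ be the space of local functions $\phi(\eta)+\sum_x\eta_x^\omega\phi_x(\eta)$.

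We use the following results from [E, Sections 3.3 and 8.2, Appendix B.2]. The last two go back to [Q].

* **(E1)** In a square with at least two empty sites, every rearrangement can be realized by allowed jumps.
* **(E2)** A closed form with components in $\overline{T^\omega}$ is a linear combination of the $\mathsf j^{1,i}$ and $\mathsf j^{\omega,i}$, plus an element of $\overline{dT^\omega}$.
* **(E3)** The component $\mathsf h^{\omega,i}$ of $\mathsf j^{\omega,i}$ orthogonal to $dT^\omega$ has squared norm $w^2p(\omega)^2+\sigma{\rm Var}_p(\omega)$.

In [E], $\omega$ is smooth and $p$ is arbitrary. Step functions are covered by placing one atom in each arc.

The orthogonal projection on $\overline{T^\omega}$ commutes with permutations of sites and with multiplication by functions of $\eta$. It therefore preserves closedness and commutes with $d$. It follows that $\mathsf h^{\omega,i}$ is orthogonal to every $d\phi$ and is linear in $\omega$. By polarization and reflection symmetry,
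$$(\mathsf h^{\omega,i},\mathsf j^{\omega',l})=\delta_{il}\big(w^2p(\omega)p(\omega')+\sigma{\rm Cov}_p(\omega,\omega')\big).\tag{3.5}$$

### 3.3. Entropy bounds the cost

For a local function $g$, write $\langle Gg\rangle_N=\mathbb E_{\mathbb Q_N}\int N^{-2}\sum_xG(t,x/N)\tau_xg\,dt$.

**Proposition 3.3.** *In Lemma 3.2(ii), suppose that the entropy is at most $N^2(I+o(1))$, and that $\pi^N$ converges in probability to a trajectory $f$. Then $f$ has cost at most $I$ for the perturbed dynamics. Moreover, $\langle Gg\rangle_N\to\iint G\mu_{\rho,p}(g)$ for every continuous local $g$ that vanishes on full configurations.*

*Proof.* **First step: local equilibrium.** Along a subsequence, $\langle Gg\rangle_N\to\iint G\nu_{t,u}(g)$ for translation invariant probability measures $\nu_{t,u}$. We must show that $\nu=\mu_{\rho,p}$ where $\rho<1$.

Call a local function $\psi$ of the colours *mobile* if it depends only on $\eta$, or if it vanishes unless a given square contains two empty sites. Let $\psi'$ be obtained from $\psi$ by permuting the sites of a larger square $B$. By (E1), $\psi'-\psi$ lies in the range of $\sum_{b\subset B}\nabla_b$. Hence
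$$\psi'-\psi=\sum_{b\subset B}g_b,\qquad g_b\text{ odd on }b.\tag{3.6}$$
By (3.3), $\nu(\psi')=\nu(\psi)$.

Now apply (3.6) with $\psi'=\tau_{e_i}\psi$. For any local colour function $g$, (3.3) gives
$$\big|\langle Gg\,(\tau_{y+e_i}\psi-\tau_y\psi)\rangle_N\big|\le C/N,$$
uniformly in $y$ outside a fixed box. Summing along paths, we may replace $\tau_y\psi$ by the average of the translates of $\psi$ over a box of side $\iota N$, with error $O(\iota)$.

For $g=\psi=\eta_0$, this gives $\nu(\eta_0\eta_y)=\rho^2$ for large $y$. The empirical density is thus $\rho$, $\nu$-almost surely. If $\rho<1$, there are infinitely many empty sites, so $\nu$ is exchangeable. By de Finetti's theorem, it is a mixture of measures $\mu_{\rho,p'}$, where $p'$ has mean $p$.

Take $\psi=\eta_0^\omega(1-\eta_{e_1})(1-\eta_{e_2})$. Under $\nu$, its averages over large fixed boxes are close to $(1-\rho)^2$ times those of $\eta^\omega$. Approximating $\rho$ in $L^1$ by continuous functions, we see that its averages at scale $\iota N$ converge to $\rho(1-\rho)^2p(\omega)$, as $N\to\infty$ and then $\iota\to0$. The choice $g=\eta_0^\omega$ now gives $\mathbb E[p'(\omega)^2]=p(\omega)^2$. Hence $p'=p$.

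**Second step: the microscopic gradient.** Fix a generation. By (3.3) and the Riesz theorem, along a further subsequence there is a square integrable field of forms $\xi_{t,u}$ such that
$$N\langle G(g_1+g_2)\rangle_N\to\iint G\,(\xi,g)$$
for all local colour forms $g$. We set $\xi=0$ where $w=0$.

A finite family of functions $g_b$, each odd on its bond, defines a form: translate each bond to the origin and add. These translations do not affect the limit above, because $\nu(g_b)=0$. In particular, $\xi$ is orthogonal to the resulting form whenever $\sum_bg_b=0$. Apply this to the differences of the indicators of successive configurations along a loop in a large box. It shows that $\xi$ is closed.

Put $\hat\omega=\omega-p(\omega)$. By (E2), the projection of $\xi$ on $\overline{T^\omega}$ equals $\sum_i(a_i\mathsf j^{1,i}+b_i\mathsf j^{\hat\omega,i})$, modulo $\overline{dT^\omega}$.

Let $\psi\in T^\omega$ be mobile, and let $g$ be the form defined by (3.6) with $\psi'=\tau_{e_i}\psi$. Its components can be chosen in $T^\omega$. Summation by parts gives $\partial_i\mu_{\rho,p}(\psi)=(\xi,g)$ in the sense of distributions. For any local $\Gamma$,
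$$\tfrac12\sum_b\mu_{\rho,p}(g_b\nabla_b\Gamma)=-\mu_{\rho,p}\big((\tau_{e_i}\psi-\psi)\Gamma\big).$$
Take for $\Gamma$ the sums $\sum\tau_x\phi$, $\sum x_l\eta_x$ and $\sum x_l\eta_x^{\hat\omega}$ over a large box. We get $(d\phi,g)=0$, and then
$$\partial_i\mu_{\rho,p}(\psi)=-\sum_x{\rm Cov}\big(\psi,\,a_i\eta_x+b_i\eta_x^{\hat\omega}\big).$$
The two functions $\psi$ of the first step give
$$\partial_i\rho=-a_iw^2,\qquad\partial_ip(\omega)=-b_i{\rm Var}_p(\omega)\quad\text{on }\{w>0\}.$$
By (3.5), $|\nabla\rho|/w$ and $w|\nabla p(\omega)|$ are bounded by $C\|\xi\|$. Approximating $w$ by $(w-\iota)_+$ shows that $f$ is regular. Moreover,
$$(\xi,\mathsf h^{\omega,i})=-p(\omega)\partial_i\rho-\sigma\,\partial_ip(\omega).\tag{3.7}$$

**Third step: the exponential martingale.** Let $\phi(t,u,\cdot)$ be a finite combination of local colour functions, with smooth compactly supported coefficients. Put
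$$Y_t=\sum_x\eta_xH(t,x/N,\theta_x)+\frac1N\sum_x\tau_x\phi(t,x/N,\cdot),\qquad g=\sum_i\mathsf j^{\partial_iH,i}+d\phi .$$
Then $N\nabla_{\{x,x+e_i\}}Y=\tau_xg_i(t,x/N)+O(1/N)$. The error is odd, so its contribution is negligible by (3.3).

Apply the entropy inequality to the exponential martingale of $Y$, and expand the jump terms to second order. With $\mathbf b=\lambda\mathbf e+\nabla U$, we obtain
$$-\iint\Big[\rho p(\partial_tH)+(\xi,g)+2\sum_i(\mathsf j^{\mathbf b_i,i},g)+(g,g)+\gamma\rho\langle\!\langle(1+[Z])(e^{[H]}-1)\rangle\!\rangle\Big]\le I .$$
Choose $\phi$ so that $g\to\sum_i\mathsf h^{\partial_iH,i}$ in $L^2$. In the third term, $\mathbf b_i$ may be replaced by its conditional mean given the colour. Then (3.5) and (3.7) give (3.1). ∎

### 3.4. The stationary rate function

Let $\mathbb P_N$ be the law of the stationary process indexed by $t\in\mathbb R$. By Lemma 3.2(i), every sequence of values of $N$ has a subsequence along which $(\pi_t^N)$ satisfies a large deviation principle, with speed $N^2$ and a good rate function $\mathcal I$ [FK, Theorem 3.7]. We always work along such subsequences.

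The function $\mathcal I$ is shift invariant, and finite only on trajectories of mass $\alpha$. Put $\mathcal V(\rho_0)=\inf\{\mathcal I(f):\rho(0)=\rho_0\}$.

**Proposition 3.4.** *Let $\mathcal I(f)<\infty$.*

(i) *The cost of $f$ on $(t_0,\infty)$ is at most $\mathcal I(f)-\mathcal V(\rho(t_0))$.*

(ii) *For every perturbation, there is a trajectory $f'$ which equals $f$ for $t\le0$ and has zero cost for the perturbed dynamics on $(0,\infty)$, and on $\mathbb R$ if $\mathcal I(f)=0$. It satisfies*
$$\mathcal I(f')\le\mathcal I(f)+\iint w^2|\nabla U|^2+\gamma\rho\langle\!\langle(1+[Z])\log(1+[Z])-[Z]\rangle\!\rangle,\tag{3.8}$$
*where the integral is evaluated on $f'$.*

*Proof.* (i) Condition $\mathbb P_N$ on slowly shrinking neighbourhoods of $f$. The relative entropy is at most $N^2(\mathcal I(f)+o(1))$. The marginal at time $t_0$ accounts for at least $N^2(\mathcal V(\rho(t_0))-o(1))$ of it. Apply the chain rule for entropy and Proposition 3.3.

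(ii) Condition the past in the same way, and run the perturbed dynamics for $t>0$. Let $f'$ belong to the support of a limit law. Condition again on shrinking neighbourhoods of $f'$, of probability at least $1/N$. Proposition 3.3 applies with $I=0$.

The logarithm of the Girsanov density is the sum of a martingale of variance $O(N^2)$ and a compensator. The martingale has conditional mean $O(N^{3/2})$. The compensator, divided by $N^2$, converges in mean to the integral in (3.8). This bounds the entropy relative to $\mathbb P_N$ of laws concentrating on $f'$, and therefore bounds $\mathcal I(f')$. ∎

## 4. Entropy production and the homogeneous phase

*We prove a version of the identity of Section 1.3 for trajectories of finite cost. In Sections 4.2 and 4.3, constants depend only on an upper bound for $P$.*

### 4.1. Nonlinear test functions

**Lemma 4.1.** *Let $f$ have cost at most $I$ on an interval, and let $y=(\rho\,p(\omega_l))_l$ for finitely many step functions. Let $\Psi(t,u,y)$ be smooth, with compact time support in that interval, and put $H=\sum_l\partial_{y_l}\Psi\,\omega_l$. Then*
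$$-\iint\big[(\partial_t\Psi)(t,u,y)+\mathcal A(H)+\mathcal H(H)\big]\le I .$$

*Proof.* Let $\ell_\iota$ be an even spatial mollifier. For bounded $g$, the commutator
$$C_\iota g=w\nabla(\ell_\iota*g)-\nabla(\ell_\iota*(wg))=\int\nabla\ell_\iota(u-u')\big(w(u)-w(u')\big)g(u')\,du'$$
satisfies $\|C_\iota g\|_2\le C\|g\|_\infty\|\nabla w\|_2$. Difference quotients of $w$ converge in $L^2$. Hence $C_\iota g_\iota\to-g\nabla w$ in $L^2$ whenever $g_\iota\to g$ boundedly in measure.

This first gives $w\nabla(\ell_\iota*y)\to w\nabla y$. Therefore $g_\iota=\partial_y\Psi(t,u,\ell_\iota*y)$ satisfies $wg_\iota\to w\,\partial_y\Psi(t,u,y)$ in $L^2H^1$. A second application gives $w\nabla H_\iota\to w\nabla H$ in $L^2$, where $H_\iota=\sum_l(\ell_\iota*g_\iota)_l\,\omega_l$.

All spatial fluxes in $\mathcal A$ are $w$ times an $L^2$ function, and $\sigma\asymp w^2$. The terms $\mathcal A$ and $\mathcal H$ thus converge. To use $H_\iota$ in (3.1), include an even time mollifier in both convolutions, and remove it before letting $\iota\to0$. The time-derivative term is then exactly the integral of $\partial_t\Psi$ at the mollified $y$. ∎

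### 4.2. Two pointwise inequalities

**Lemma 4.2.** *Let $p$ be a probability density on the circle. Put $q=p(\mathbf e)$ and*
$$\Xi=\int(p-1)\log p\,d\theta-2|q|^2 .$$
*Then $\int p\log p\ge|q|^2$ and*
$$|q|^4+\|p-1-2q\cdot\mathbf e\|_{1}^2\le C\,\Xi.\tag{4.1}$$
*If $\delta\le p\le1/\delta$ with $\delta\le1/2$, then also $\int(1+p)\log^2p\le C|q|^2+C\,\Xi\log^2\delta$.*

*Proof.* Let $\nu$ be the density proportional to $e^{2q\cdot\mathbf e}$. Since $\int e^{2q\cdot\mathbf e}\le e^{|q|^2}$,
$$\int p\log p\ge|q|^2+\int p\log(p/\nu).$$
View $q$ as a complex number. Then $\int p\,|1-\bar qe^{i\theta}|^2=1-|q|^2$ and $\int\log|1-\bar qe^{i\theta}|=0$. Jensen's inequality gives Szegő's bound $-\int\log p\ge-\log(1-|q|^2)$. Adding the two bounds,
$$\Xi\ge\int p\log(p/\nu)+|q|^4/2 .$$
Pinsker's inequality yields (4.1). For the last claim, use $|\log\nu|\le C|q|$ and, for $x=p/\nu$, the bound $(1+x)\log^2x\le C(x\log x-x+1)\log^2\delta$. ∎

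Fix a small $h_0>0$, and let $\Phi$ satisfy
$$\Phi''=\frac{\varpi}{2P_c^2\rho(1-\rho)^2},\qquad\varpi=(1+k)\min\Big(1,\frac{1-\rho}{h_0}\Big).$$
Thus $\Phi''\asymp w^{-2}$. For $x,v\in\mathbb R^2$, put
$$R_P=\Phi''|x|^2-2P(\Phi''w^2-\sigma')\,v\cdot x+2\rho|v|^2 .$$
We write $R_0$ and $R_c$ for its values at $P=0$ and $P=P_c$.

**Lemma 4.3.** *There is a smooth function $B$, compactly supported in $(0,1)$ and vanishing at $\rho_c$, such that*
$$R_c\ge c\Big(kR_0+\frac{|x-2P_cw^2v|^2}{w^2}\Big),\qquad R_0\le CR_c+B'(\rho)\,v\cdot x.\tag{4.2}$$

*Proof.* With $y=2P_cw^2v$,
$$2P_c^2\rho(1-\rho)^2R_c=\varpi|x|^2-(\varpi+1-k)\,x\cdot y+|y|^2 .$$
For $\rho\le1-h_0$, the right side equals $|x-y|^2+k|x|^2$. For $\rho>1-h_0$, we have $|1-k|\le Ch_0\varpi$ and $\varpi\le2+Ch_0$. Hence $(\varpi+1-k)^2\le3\varpi$ for small $h_0$, and $R_c\ge cR_0$ there. This proves the first bound.

Choose a compact interval in $(0,1)$ whose interior contains the zeros of $k$. On it, $R_0\le C(|x-y|^2+2x\cdot y)$, so we take $B'=4CP_cw^2$ there. Outside it, $R_0+|B'v\cdot x|\le C'R_c$. ∎

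### 4.3. The entropy inequality

Let $\delta=2^{-n}$. Define $\Pi$ as $(1-\delta)$ times the average over arcs of generation $n$, plus $\delta$ times the average over the circle. This is a self-adjoint Markov operator. The density $\bar p=\Pi p$ takes values in $[\delta,1/\delta]$.

From now on, $q$ and $\Xi$ refer to $\bar p$. We evaluate $R_P$ at $x=\nabla\rho$ and $v=\sqrt\gamma\,q$, and set
$$\Upsilon=\int\frac{|\nabla\bar p|^2}{\bar p}d\theta\ \ge|\nabla q|^2,\qquad E(t)=\int\Big[\Phi(\rho)+\rho\int\bar p\log\bar p\,d\theta\Big]du .$$
Integrating the second bound of (4.2) by parts gives
$$\int R_0\le C\int R_c+C\|\rho-\rho_c\|_2\Big(\gamma\int\sigma\Upsilon\Big)^{1/2}.\tag{4.3}$$
Since $2j$ is the maximal order of a zero of $k$, we have $|\int_x^y\sqrt k|\ge c|y-x|^{j+1}$. Poincaré's inequality, applied to a primitive of $\sqrt k$ composed with $\rho$, yields
$$\int|\rho-\alpha|^{2j+2}\le C\int k(\rho)|\nabla\rho|^2\le C\int R_c.\tag{4.4}$$

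**Proposition 4.4.** *Let $f$ have cost at most $I$ on $\mathbb R$, and let $\delta\le h\le c/\log^2\delta$. For smooth compactly supported $g(t)\in[0,1]$,*
$$-\int g'E+\int g\int\Big[\tfrac12\sigma\Upsilon+\tfrac12\gamma\rho\,\Xi+R_P-ChR_0\Big]\le\frac Ih+C\lambda^2\delta\int g .$$

*Proof.* Apply Lemma 4.1 to $hg$ times the integrand of $E$. The corresponding test function is $hgG$, with
$$G=\Phi'(\rho)+\Pi\log\bar p .$$
To justify this choice, first replace $\Phi$ by smooth approximations with second derivative at most $C/w^2$. In the angular term, replace $(\rho,\rho\bar p)$ by $(\rho+\iota,\rho\bar p+\iota)$. Then $w|\nabla G|\le C_\delta(|\nabla\rho|/w+w\max_\theta|\nabla\bar p|)$ uniformly in the approximation, and dominated convergence applies.

Since $p(\nabla\Pi\log\bar p)=0$,
$$\mathcal A(G)=\Phi''\nabla\rho\cdot J-\sigma\Upsilon+2\lambda\sigma\int\Pi(p\,\mathbf e)\cdot\nabla\log\bar p\,d\theta-\gamma\rho(\Xi+2|q|^2).$$
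We have $|p(\mathbf e)-q|\le C\delta$ and $|\Pi(p\,\mathbf e)-\bar p\,\mathbf e|\le C\delta(1+\bar p)\le C\sqrt{\delta\bar p}$. The third term is therefore $2\lambda\sigma\,{\rm div}\,q+O(\lambda\sigma\sqrt{\delta\Upsilon})$. After an integration by parts,
$$-\int\mathcal A(G)\ge\int\Big[\tfrac34\sigma\Upsilon+\gamma\rho\,\Xi+R_P-\delta R_0\Big]-C\lambda^2\delta .$$
Finally, $|h[G]|\le1$. Jensen's inequality and Lemma 4.2 give
$$\mathcal H(hgG)\le Ch^2g\,\big(R_0+\sigma\Upsilon+\gamma\rho\,\Xi\log^2\delta\big).$$
Divide by $h$ and choose $c$ small. ∎

### 4.4. Proof of Theorem 2.2

Let $\mathcal I(f)=0$, and normalize $\Phi(\alpha)=\Phi'(\alpha)=0$. The form $R_P$ is a convex combination of $R_0$ and $R_c$. Also $R_c\le2R_0$, since $R_c(x,-v)\ge0$. Thus $R_P\ge R_c/2$.

Apply Proposition 4.4 with $I=0$ and $h=\delta$, and absorb $\delta R_0$ by (4.3). With $\mathcal D=\int(R_c+\rho\Xi)$, we obtain $E'\le-c\mathcal D+C\delta$ in the sense of distributions. By (4.1) and (4.4), $E\le C(\mathcal D+\mathcal D^{1/(j+1)})$. Here the constants depend on $\gamma$, but not on $\delta$. Hence
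$$E'\le-c\min(E,E^{j+1})+C\delta .$$
As $E$ is bounded on $\mathbb R$, this forces $E\le C\delta^{1/(j+1)}$.

Letting $\delta\to0$ gives $\rho=\alpha$ and $p=d\theta$. Every subsequential rate function is good and vanishes only at this trajectory, which proves (2.1). ∎

## 5. The near-critical limit

*We work in the scaling (2.2), with slow time $s=\varepsilon^2t$ and $\varphi^\varepsilon=(\rho-\rho_c)/a$. We show that the cost converges to the action of a Cahn–Hilliard equation.*

We take $\delta\asymp\varepsilon^{20}$ and normalize $\Phi(\rho_c)=\Phi'(\rho_c)=0$. Norms $\|\cdot\|$ are in $L^2(ds\,du)$, over any interval of unit length in $s$.

**Lemma 5.1.** *Let $f^\varepsilon$ have cost at most $Ma^2\varepsilon^2$ on $\mathbb R$. Then $E\le Ca^2$ at almost every time, $\varphi^\varepsilon$ is bounded in $L^{2j+2}$ on unit intervals, and*
$$\|\nabla\rho/w\|+\|\sqrt\rho\,v\|+\|w\nabla v\|\le Ca,\qquad\|J/w\|+\|w\sqrt\Upsilon\|\le Ca\varepsilon,\qquad\|\sqrt{\rho\,\Xi}\|\le Ca\varepsilon^2 .$$
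*The constants depend only on $M$, $r$ and $m$.*

*Proof.* Put $\mathcal D=(a\varepsilon)^{-2}\int(\sigma\Upsilon+\gamma\rho\Xi+R_c)$. By (4.4) and (4.3),
$$\int|\varphi^\varepsilon-m|^{2j+2}\le C\mathcal D,\qquad a^{-2}\int R_0\le C\varepsilon^2\mathcal D+C\|\varphi^\varepsilon\|_2\mathcal D^{1/2}.$$
For any $\iota>0$, the last expression is at most $\iota\mathcal D+C_\iota$ when $\varepsilon$ is small. It follows also that $E/a^2\le C(1+\mathcal D)$.

We have $R_P\ge R_c/2-C\varepsilon^2R_0$. In slow time, Proposition 4.4 with $h=\varepsilon^2$ therefore gives
$$-\int g'\,\frac E{a^2}+2c\int g\Big(\frac E{a^2}+\mathcal D\Big)\le M+C\int g .$$
Let $g$ approximate $e^{c(s-s_0)}\mathbf 1_{s\le s_0}$, which is allowed because $E$ is bounded for fixed $\varepsilon$. This bounds $E(s_0)/a^2$ and $\int_{s_0-1}^{s_0}\mathcal D$. The estimate on $J$ follows from (4.2). ∎

Consider paths $\varphi\in C(H^{-1})\cap L^2H^1\cap L^{2j+2}$ of mean $m$. Their *action* on a time interval is
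$$A(\varphi)=\sup_\psi\iint\Big[-\varphi\,\partial_s\psi-W'(\varphi)\Delta\psi+\kappa\varphi\,\Delta^2\psi-\chi|\nabla\psi|^2\Big],$$
where $\psi$ is smooth and compactly supported in that interval. By the Riesz theorem, $A(\varphi)<\infty$ if and only if
$$\partial_s\varphi=\Delta\big(W'(\varphi)-\kappa\Delta\varphi\big)-2\chi\Delta\psi_0\tag{5.1}$$
for some $\psi_0\in L^2H^1$. In that case $A(\varphi)=\chi\iint|\nabla\psi_0|^2$.

**Proposition 5.2.** *In the setting of Lemma 5.1, $(\varphi^\varepsilon)$ is relatively compact in $C(\mathbb R;H^{-1})$ as $\varepsilon\to0$. Its limits $\varphi$ are bounded in $L^2H^2$ on unit intervals, and have the following properties.*

(i) *If the cost of $f^\varepsilon$ on a slow time interval is at most $(I+o(1))a^2\varepsilon^2$, then $A(\varphi)\le I$ there.*

(ii) *Let $\psi_0(s,u)$ be smooth and compactly supported in $s>0$. Suppose that $f^\varepsilon$ has zero cost on $(0,\infty)$ for the perturbation*
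$$U=a\varepsilon^2\psi_0,\qquad Z=2a\varepsilon^3P_c(1-\rho_c)\,\mathbf e\cdot\nabla\psi_0 .$$
*Then $\varphi$ solves (5.1) for $s>0$, and the integral in (3.8) equals $a^2\varepsilon^2(\chi\iint|\nabla\psi_0|^2+o(1))$.*

*Proof.* Pass to a subsequence along which $\varphi^\varepsilon\rightharpoonup\varphi$ in $L^2_{\rm loc}H^1$. Note that $\rho\to\rho_c$ boundedly in measure.

**First step: the first harmonic.** The bound on $J$ gives $2Pw^2v=\nabla\rho+O(a\varepsilon)$ in $L^2$. Moreover, $\nabla(\sigma v)-\sigma\nabla v=O(a^2)$ in $L^1$. Thus, weakly in $L^2$,
$$\frac{\sigma v}a\rightharpoonup\frac{d\,\nabla\varphi}{2P_c(1-\rho_c)},\qquad\frac{\sigma\nabla v}a\rightharpoonup\frac{d\,\nabla^2\varphi}{2P_c(1-\rho_c)}.\tag{5.2}$$
In particular, $\varphi$ is bounded in $L^2H^2$ on unit intervals.

**Second step: the second harmonic.** Put $Q=\bar p(\mathbf e\otimes\mathbf e)-\frac12{\rm Id}$. By (4.1), $\|\sqrt\rho\,Q\|\le Ca\varepsilon^2$.

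Let $\zeta(s,u)$ be a smooth, compactly supported, symmetric and traceless matrix field. Set $H=\zeta:\Pi(\mathbf e\otimes\mathbf e)$. Testing (3.1) with $\pm a\varepsilon^3H$ gives $\iint\mathcal A(H)\,du\,ds=O(a\varepsilon)$. On the other hand, (4.1) and Lemma 5.1 give, in $L^1$,
$$\mathcal A(H)=-\varepsilon^{-2}\rho\,Q:\zeta+P\sigma\,v\cdot{\rm div}\,\zeta+O(a\varepsilon).$$
Here we used $\int(\zeta:\mathbf e\otimes\mathbf e)(2q\cdot\mathbf e)\,\mathbf e\,d\theta=\zeta q/2$. With (5.2), we conclude that
$$\frac{\rho\,Q}{a\varepsilon^2}\rightharpoonup-\frac d{2(1-\rho_c)}\Big(\nabla^2\varphi-\tfrac12\Delta\varphi\,{\rm Id}\Big).\tag{5.3}$$

**Third step: the density.** Apply Lemma 4.1 to
$$\Psi=a\varepsilon^2\big[\rho\psi+2\varepsilon P(1-\rho)\,\rho q\cdot\nabla\psi\big],\qquad\psi=\psi(s,u).$$
The corresponding test function is $a\varepsilon^2G$, where
$$G=\psi+\varepsilon Y\cdot\Pi\mathbf e-2\varepsilon P\rho q\cdot\nabla\psi,\qquad Y=2P(1-\rho)\nabla\psi .$$
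Direct substitution gives
$$\mathcal A(G)=J\cdot\nabla\psi-\rho v\cdot Y+P\sigma\,{\rm div}\,Y+\big(2P\sigma Q-\varepsilon^2\sigma\nabla v\big):\nabla Y+\mathcal R,$$
$$|\mathcal R|\le C\varepsilon|J|\big(|q|+|\nabla q|+|\nabla\rho|\big)+C\big(\sigma|q|^2+\delta\big)(1+|\nabla\rho|).$$
By Lemma 5.1 and (4.1), $\mathcal R=O(a^2\varepsilon^2)$ in $L^1$. The same bound holds for the terms in which $\nabla Y$ differentiates $\rho$ in the fourth summand. The first three summands integrate to $-\int D(\rho)\nabla\rho\cdot\nabla\psi+O(\delta/\varepsilon)$.

For the quadratic term, $w\nabla(G-\psi)\to0$ in $L^2$ and $\langle\!\langle[Y\cdot\Pi\mathbf e]^2\rangle\!\rangle-|Y|^2\to0$ in measure. Hence, in $L^1$,
$$\frac{\mathcal H(a\varepsilon^2G)}{a^2\varepsilon^4}\to\big(\rho_c(1-\rho_c)+2P_c^2\rho_c(1-\rho_c)^2\big)|\nabla\psi|^2=\chi|\nabla\psi|^2 .$$

Define
$$\tilde\varphi^\varepsilon=\varphi^\varepsilon-\frac{2\varepsilon P}a{\rm div}(w^2q),\qquad W_\varepsilon'(\varphi^\varepsilon)=\frac1{a\varepsilon^2}\int_{\rho_c}^\rho D,\qquad S_\varepsilon=2P(1-\rho)\Big(\frac{2P\sigma Q}{a\varepsilon^2}-\frac{\sigma\nabla v}a\Big).$$
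After division by $a^2\varepsilon^2$, we have proved
$$-\iint\Big[\tilde\varphi^\varepsilon\partial_s\psi+W_\varepsilon'(\varphi^\varepsilon)\Delta\psi+S_\varepsilon:\nabla^2\psi+\chi|\nabla\psi|^2\Big]du\,ds\le I+o(1).\tag{5.4}$$
The error depends on $\psi$ only through its support and its spatial $C^2$ norm.

**Fourth step: passage to the limit.** Since $\int\rho|q|^2\le E$, we have $\|\tilde\varphi^\varepsilon-\varphi^\varepsilon\|_{H^{-1}}\le C\varepsilon$ at almost every time. Since $D=(1+r\varepsilon^2)k-r\varepsilon^2$, we have $W_\varepsilon'\to W'$ locally uniformly, and $|W_\varepsilon'(y)|\le C(1+|y|^{2j+1})$.

In (5.4), take $I=M$ and let $\psi$ approximate $\pm L\mathbf 1_{[s,s']}\psi_1(u)$, with $|s'-s|\le1$. This gives
$$|\langle\varphi^\varepsilon(s')-\varphi^\varepsilon(s),\psi_1\rangle|\le M/L+C|s'-s|^{1/(2j+2)}+CL|s'-s|+o(1).$$
Together with the $L^\infty L^2$ bound, this proves compactness in $C(\mathbb R;H^{-1})$. By interpolation, $\varphi^\varepsilon\to\varphi$ in $L^2_{\rm loc}$, so $W_\varepsilon'(\varphi^\varepsilon)\to W'(\varphi)$ in $L^1_{\rm loc}$. By (5.2) and (5.3),
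$$\iint S_\varepsilon:\nabla^2\psi\to-(d+P_c^2d^2)\iint\Delta\varphi\,\Delta\psi .$$
This proves (i).

In case (ii), small multiples of $\pm\Psi$ turn Lemma 4.1 into an equality without $\mathcal H$. The additional term (3.2), evaluated at $G$ and divided by $a\varepsilon^2$, converges to $2\chi\nabla\psi_0\cdot\nabla\psi$. This gives (5.1). Expanding (3.8) to second order in $[Z]$ gives the last claim. ∎

## 6. Proof of the phase separation

*The limiting action is reversible with respect to $F/\chi$. We combine this with the balance of probability fluxes in the stationary state.*

### 6.1. The Cahn–Hilliard equation

We use the following standard properties of (5.1); see [T, Chapter III] for the underlying estimates.

**(C1)** Solutions are unique. They depend continuously in $C(H^{-1})$ on $\varphi(0)\in H^{-1}$ and on $\psi_0\in L^2H^1$. This follows from the $H^{-1}$ estimate for a difference of solutions, since $W''\ge-r$.

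**(C2)** If $\varphi(0)\in H^1$, the solution exists and belongs to $C(H^1)\cap L^2H^3$. If $\varphi^*$ is its time reversal on $[0,T]$, the chain rule for $F$ gives
$$A(\varphi)-A(\varphi^*)=\big(F(\varphi(T))-F(\varphi(0))\big)/\chi.\tag{6.1}$$

**(C3)** The set $\mathcal S$ of critical points of $F$ with mean $m$ is compact in $C^\infty$. Every solution with $\psi_0=0$ approaches $\mathcal S$ in $H^1$.

**(C4)** For $z\in\mathcal S$ and $y\in H^1$ of mean $m$, the path $z+s\,e^{-(1-s)\Delta^2}(y-z)$, $0\le s\le1$, has finite action in both directions. These actions tend to zero with $\|y-z\|_{H^1}$, uniformly in $z$.

Since $W$ is a polynomial, the Lyapunov–Schmidt reduction identifies $\mathcal S$ locally with a finite-dimensional real analytic set. Such sets are locally connected by piecewise $C^1$ arcs [BM]. Traversing an arc of $\mathcal S$ slowly has arbitrarily small action.

### 6.2. Proof of Theorem 2.4

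Take any sequence $\varepsilon\to0$ and, for each $\varepsilon$, any subsequential rate function $\mathcal I_\varepsilon$. Let $\mathcal J_\varepsilon$ be the contraction of $\mathcal I_\varepsilon/(a^2\varepsilon^2)$ to the path $\varphi^\varepsilon\in C(\mathbb R;H^{-2})$.

By Propositions 3.4(i) and 5.2, these functionals are equicoercive. Along a subsequence, they $\Gamma$-converge to a good, shift invariant rate function $\mathcal J$ with minimum $0$. The paths $\varphi^N$ then satisfy the large deviation bounds with rate $\mathcal J$, in the iterated limit of Theorem 2.4. It suffices to prove that
$$V(y):=\inf\{\mathcal J(\varphi):\varphi(0)=y\}=\big(F(y)-\min F\big)/\chi .$$

**First step: dynamic programming.** Propositions 3.4(i) and 5.2(i), applied to a recovery sequence, give
$$\mathcal J(\varphi)\ge V(\varphi(s))+A_{[s,s']}(\varphi).\tag{6.2}$$
Conversely, every path $\varphi$ of finite action on $[0,T]$ has an extension to $\mathbb R$ with
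$$\mathcal J(\varphi)\le V(\varphi(0))+A_{[0,T]}(\varphi).\tag{6.3}$$
For smooth $\psi_0$, this follows from Propositions 3.4(ii) and 5.2(ii), applied to a recovery sequence for $V(\varphi(0))$, and from uniqueness. The general case follows from (C1) and the compactness of the level sets of $\mathcal J$.

Put $\Theta=V-F/\chi$. A path with $\mathcal J=0$ visits $H^1$, so $V$ is finite on $\mathcal S$ by (6.3) and (C4). By the last remark of Section 6.1, $V$ and $F$ are locally constant on $\mathcal S$. Thus $\Theta$ takes finitely many values there.

**Second step: relaxation.** For all $M,\iota>0$, there is $T$ with the following property. Every path with $\mathcal J\le M$ stays at $H^{-2}$-distance less than $\iota$ from $\mathcal S$ during some interval $[n,n+1]\subset[1,T]$, $n\in\mathbb N$.

Indeed, the total action of such a path is at most $M$. If the claim failed, integer shifts and compactness would produce a path of zero action on $[0,\infty)$ which does not approach $\mathcal S$. This contradicts (C3).

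By the $L^2H^2$ bound and interpolation, any such interval contains a time at which the $H^1$-distance to $\mathcal S$ is at most $C_M\iota^{1/4}$.

**Third step: $\Theta$ is constant on $\mathcal S$.** Suppose not. Let $\mathcal S_0$ be the set of its minimizers in $\mathcal S$, and let $\mathcal S_1=\mathcal S\setminus\mathcal S_0$. Both sets are compact. Let $M_0<\infty$ be the infimum of $V(\varphi(0))+A(\varphi)$ over paths of any duration from $\mathcal S_0$ to $\mathcal S_1$.

Fix a small $\iota>0$. Give the integer $n$ the label $i\in\{0,1\}$ if $\varphi^N$ stays within $\iota$ of $\mathcal S_i$ during $[n,n+1]$. Other integers have no label. Let $p_{il}$ be the probability that $0$ has label $i$ and the next labelled integer has label $l$. In any time interval, the numbers of transitions $0\to1$ and $1\to0$ differ by at most one. Stationarity therefore gives
$$p_{01}=p_{10}.$$

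For any $n$, the probability of label $0$ at time $0$ and label $1$ at time $n$ is at most $n\,p_{01}$. By (6.3), the exponential cost of $p_{01}$ is at most $M_0$. By the second step, a long enough stretch without labels has cost greater than $M_0+1$.

The upper bound for $p_{10}$ thus provides a path with $\mathcal J\le M_0+\iota$ which is close to $\mathcal S_1$ on $[0,1]$, and close to $\mathcal S_0$ on a later unit interval. Choose times $s<s'$ at which it is $H^1$-close to points $z_1\in\mathcal S_1$ and $z_0\in\mathcal S_0$. By (6.2), (6.3) and (C4), as $\iota\to0$,
$$M_0\ge V(z_1)+A_{[s,s']}-o(1).$$
Reverse this portion of the path and attach its ends to $z_0$ and $z_1$. By (6.1),
$$M_0\le V(z_0)+A_{[s,s']}+\big(F(z_1)-F(z_0)\big)/\chi+o(1).$$
Hence $\Theta(z_1)\le\Theta(z_0)+o(1)$, a contradiction. Denote the constant value by $\Theta_*$.

**Fourth step: conclusion.** Let $V(y)<\infty$, and take a path with $\varphi(0)=y$ and $\mathcal J(\varphi)=V(y)$. By the second step, it comes arbitrarily $H^1$-close to $\mathcal S$ at negative times. Then (C2), (C4) and (6.2) give $y\in H^1$ and $V(y)\ge\Theta_*+F(y)/\chi$.

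Conversely, let $F(y)<\infty$. Follow the uncontrolled flow from $y$ until it is close to $\mathcal S$, and reverse it. Then (6.1), (6.3) and (C4) give $V(y)\le\Theta_*+F(y)/\chi$.

Since $\min V=0$, we have $\Theta_*=-\min F/\chi$. The limit does not depend on the subsequences, which proves the theorem. ∎

### 6.3. Proof of Theorem 2.3

The wells of $W$ are $\pm\varphi_r$, with $\varphi_r^{2j}=(2j+1)r/k_0$. Thus $\rho_\pm=\rho_c\pm a\varphi_r$, and the parameters of the theorem are those of (2.2) with $m=(2\vartheta-1)\varphi_r$. Moreover,
$$F(\varphi_ry)=\varphi_r^2\int\frac\kappa2|\nabla y|^2+r\Big(\frac{y^{2j+2}}{2j+2}-\frac{y^2}2\Big).$$
By the Modica–Mortola theorem [M], in its periodic form [CS], the minimizers $y$ with mean $2\vartheta-1$ approach $\{\mathbf 1_\Omega-\mathbf 1_{\Omega^c}:\Omega\in\mathcal O_\vartheta\}$ in $L^1$ as $r\to\infty$. They therefore do so in $H^{-2}$.

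For large $r$, the event in Theorem 2.3 is thus $\{\varphi^N\in\mathcal C\}$, where $\mathcal C$ is closed, independent of $\varepsilon$, and contains no minimizer of $F$. The level sets of $F$ are compact, so $\inf_{\mathcal C}F>\min F$. Apply Theorem 2.4. ∎

## 7. Instability at arbitrary supercritical Péclet number

*We prove Theorem 2.5 by showing that arbitrarily cheap perturbations would otherwise contradict the linearized equation.*

In this section $d=d_s(\alpha)$ and $\sigma'=\sigma'(\alpha)$. For $l\in2\pi\mathbb Z^2\setminus\{0\}$ and ${\rm Re}\,z>0$, put $c=z+\gamma+d|l|^2$ and
$$\Lambda_l(z)=z+|l|^2+\frac{(1-\alpha)\sigma'}{d^2}\Big(\sqrt{c^2+4\lambda^2d^2|l|^2}-c\Big).$$
As $\gamma\to\infty$ with $P$ fixed, $\Lambda_l(0)\to|l|^2D(\alpha)<0$. For large $\gamma$ and $l_0=2\pi e_1$, the function $\Lambda_{l_0}$ therefore has a zero $z_0>0$. Choose $z_1\in(0,z_0)$ which is not the real part of a zero of any $\Lambda_l$.

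Suppose that (2.1) holds for every $O$. Then $\mathcal I$ vanishes only at the homogeneous trajectory. Apply Proposition 3.4(ii) to that trajectory, with $Z=0$ and $U=\iota U_0$. Here $U_0=g_0(t)\cos(l_0\cdot u)$, and $g_0\ge0$ is non-zero and supported in $(0,1)$. The resulting trajectories satisfy $\mathcal I(f^\iota)\le C\iota^2$. Since $\mathcal I$ is good and shift invariant,
$$\sup_t\|\rho^\iota_t-\alpha\|_{H^{-2}}\to0\qquad(\iota\to0).$$

Normalize $\Phi(\alpha)=\Phi'(\alpha)=0$, and put $\mathcal D=\int(\sigma\Upsilon+\rho\Xi+R_0)$. Choose $B$ compactly supported in $(0,1)$, with $B(\alpha)=0$, such that $B'$ equals the coefficient of $v\cdot x$ in $R_P$ near $\alpha$. Integrating by parts, and using $|v|\le\sqrt\gamma$ for the remainder, we get $\int(R_0-R_P)\le C\|\rho-\alpha\|_2\mathcal D^{1/2}$. The proof of Proposition 4.4 with $h=\delta$, followed by interpolation, then gives
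$$E'+c_1(E+\mathcal D)\le C\|\rho-\alpha\|_{H^{-2}}^2+C\iota^2\mathbf 1_{[0,1]}+C\delta.\tag{7.1}$$

Let $M_\iota=\max_te^{-z_1t}\|\rho_t^\iota-\alpha\|_{H^{-2}}$, attained at $t_\iota$. Along a subsequence, one of two cases occurs.

* If $M_\iota=O(\iota)$, set $a=\iota$.
* If $M_\iota/\iota\to\infty$, set $a=M_\iota e^{z_1t_\iota}$ and shift the time origin to $t_\iota$.

In both cases $a\to0$. Take $\delta=o(a^2)$. By (7.1), $E(t)+\int_t^{t+1}\mathcal D\le Ca^2(e^{2z_1t}+o(1))$.

Along a subsequence, $(\rho-\alpha)/a$ converges to some $\varphi$, locally uniformly in $H^{-2}$, because its current is bounded in $L^2_{\rm loc}$. By Pinsker's inequality, $\rho(\bar p-1)/(\alpha a)$ converges as a measure to some $g$ with $g(1)=0$. Both limits have size $O(e^{z_1t})$. The nonlinear terms in the hydrodynamic equation are $O(a^2)$ in $L^1_{\rm loc}$. Therefore
$$\begin{aligned}
\partial_t\varphi&=\Delta\varphi-2\alpha(1-\alpha)\big(\lambda\,{\rm div}\,g(\mathbf e)+\Delta U_0\big),\\
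\partial_tg&=d\Delta g-2\lambda d\big(\mathbf e\cdot\nabla g-{\rm div}\,g(\mathbf e)\big)-\frac{2\lambda\sigma'}\alpha\,\mathbf e\cdot\nabla\varphi-\gamma g,
\end{aligned}$$
with $U_0$ replaced by $0$ in the second case.

Multiply by $e^{-z_1t}$ and take Fourier transforms, in the sense of tempered distributions. Solve the second equation for $g$ and impose $g(1)=0$, using $\int(c+ib\cos\theta)^{-1}d\theta=(c^2+b^2)^{-1/2}$. This gives, on the line ${\rm Re}\,z=z_1$,
$$\Lambda_l(z)\,\hat\varphi_l(z)=2\alpha(1-\alpha)|l|^2\,\hat U_{0,l}(z).$$

In the second case, this forces $\varphi=0$, although $\|\varphi(0)\|_{H^{-2}}=1$. In the first case, $\varphi$ and $g$ vanish for $t\le0$, so the identity holds for Laplace transforms on ${\rm Re}\,z>z_1$. At $(l_0,z_0)$, the left side vanishes and the right side does not. Both cases are impossible. ∎

## Appendix A. The self-diffusion coefficient

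*We use the orthogonal expansion of [LOV]. The additional ingredient is a coercivity estimate which loses only the logarithm of the degree.*

**Proposition A.1.** *On every compact interval of $(0,1)$, $|d_s^{(l)}|\le C^{l+1}\,l!\,\log^l(l+2)$ for all $l\ge0$.*

By the Denjoy–Carleman theorem [R, Theorem 19.11], a function with these bounds cannot vanish to infinite order unless it vanishes identically. The function $k$ satisfies the same bounds, and is positive at $0$ and $1$. Proposition 2.1 follows.

*Proof.* Let $\mathbb Z^2_*=\mathbb Z^2\setminus\{0\}$. Products of the variables $\Psi_x=(\eta_x-\rho)/w$ identify $L^2$ of the Bernoulli measure with $\ell^2$ of the finite subsets of $\mathbb Z^2_*$. We write $g_n$ for the component of degree $n$.

Let $T_b$ be the exchange on a bond of $\mathbb Z^2_*$. For $|z|=1$, let $U_z$ be the shift by $z$, with the content of $z$ sent to $-z$. These permutations preserve the degree and do not depend on $\rho$. Multiplication by $1-\eta_z$ is the projection $Q_z$ on the vector $(\sqrt{1-\rho},-\sqrt\rho)$ in the basis $(1,\Psi_z)$. It is analytic in $\rho$ and changes the degree by at most one.

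Put $\mathcal E(g)=\sum_b\|(T_b-1)g\|^2$. Spohn's variational formula [S] reads
$$2d_s=\inf_{g\text{ local}}\Big\{\sum_{|z|=1}\big\|Q_z\big(z\cdot e_1+(U_z-1)g\big)\big\|^2+\mathcal E(g)\Big\}=\inf_{v\in X}\langle v+v_0,\mathsf A(v+v_0)\rangle .$$
Here $X$ is the closure of the vectors $((U_z-1)g,(T_b-1)g)_{z,b}$. It is graded and independent of $\rho$. The vector $v_0$ has degree zero, and $\mathsf A=\bigoplus_zQ_z\oplus{\rm Id}$.

**First step: coercivity.** With $\|v\|_*^2=\sum_n\|v_n\|^2/\log(n+2)$, we claim that
$$\langle v,\mathsf Av\rangle\ge c\|v\|_*^2\qquad(v\in X).\tag{A.1}$$
Let $y=(U_z-1)g$. Conjugation by $U_z$ maps all but finitely many bond exchanges to bond exchanges. The remaining ones become products of boundedly many bond exchanges. Thus $\mathcal E(y_n)\le C\mathcal E(g_n)$.

Let $a_xy$ be the coefficient of $\Psi_x$ in $y$. The function $x\mapsto\|a_xy_n\|$ has squared $\ell^2$ norm $n\|y_n\|^2$, and Dirichlet energy at most $\mathcal E(y_n)$. For any $M\ge1$, there is therefore $x$ with $|x|\le C\sqrt{M(n+1)}$ and $\|a_xy_n\|^2\le\|y_n\|^2/M$. The effective resistance between $z$ and $x$ in $\mathbb Z^2_*$ is at most $C\log(2+|x|)$. Hence
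$$\|a_zy_n\|^2\le\frac2M\|y_n\|^2+C_M\log(n+2)\,\mathcal E(g_n).$$
Write $y=y'+\Psi_za_zy$. Then $\|Q_zy\|=\|\sqrt{1-\rho}\,y'-\sqrt\rho\,a_zy\|$, and so
$$\|y\|_*^2\le C\|Q_zy\|^2+C\|a_zy\|_*^2\le C\|Q_zy\|^2+\frac CM\|y\|_*^2+C_M\mathcal E(g).$$
Taking $M$ large proves (A.1).

**Second step: truncation.** Let $2d_n(\rho)$ be the infimum over the vectors of $X$ of degree at most $n$. Then $d_n\downarrow d_s$. By (A.1), the compression of $\mathsf A$ to this subspace has an inverse of norm at most $C\log(n+2)$. A Neumann series extends $d_n$ analytically to discs of radius $c/\log(n+2)$, where it is bounded by $C\log(n+2)$.

To estimate $d_n-d_s$, we use a Combes–Thomas argument. Let $y=v+v_0$, where $v$ is the minimizer at some level $n'$. Let $\mathsf W$ multiply degree $n$ by $e^{\iota\sqrt{n+1}}$. The Euler equation gives $\langle\mathsf W^2y,\mathsf Ay\rangle=\langle\mathsf W^2v_0,\mathsf Ay\rangle\le C$. Since $\mathsf A$ changes the degree by at most one,
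$$|\langle x,(\mathsf W\mathsf A\mathsf W^{-1}-\mathsf A)x\rangle|\le C\iota\sum_n\frac{\|x_n\|^2}{\sqrt{n+1}}\le C\iota\|x\|_*^2 .$$
For small $\iota$, (A.1) now gives $\|\mathsf Wy\|_*\le C$, uniformly in $n'$. Truncating $y$ at degree $n$ and letting $n'\to\infty$, we obtain
$$0\le d_n-d_s\le Ce^{-c\sqrt n}.$$

**Third step: derivatives.** The function $d_{n+1}-d_n$ is bounded by $C\log(n+2)$ on the discs above, and by $Ce^{-c\sqrt n}$ on their real diameters. By the two-constants theorem, it is bounded by $Ce^{-c'\sqrt n}$ on the discs of half the radius. Cauchy's estimate gives
$$|d_s^{(l)}|\le C^{l+1}l!\sum_{n\ge0}\log^l(n+2)\,e^{-c'\sqrt n}.$$
Splitting the sum at $n=(l+2)^4$ proves the proposition. ∎
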